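\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\B}{\mathcal B}
\newcommand{\CE}{\mathcal C^*}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\map}{\operatorname{map}}

\begin{document}

\title{Rational Gottlieb elements beyond twice the dimension\footnote{2020 Mathematics Subject Classification: 55P62, 55Q52, 17B56. Key words and phrases: Gottlieb group, evaluation map, $2N$-conjecture, Sullivan model, Lie algebra cohomology.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
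\maketitle

\begin{abstract}
The $2N$-conjecture predicts that the rational Gottlieb groups of a simply connected finite complex of dimension $N$ vanish in degrees $q\ge 2N$. We show that it is false, even for closed manifolds. We construct closed simply connected smooth manifolds, of dimensions $N$ tending to infinity, with a non zero rational Gottlieb group in degree $\frac94N-O(1)$.
\end{abstract}

\section{Introduction}

Throughout, spaces are simply connected and vector spaces are rational. Let $X$ be a finite CW-complex and let $\map_1(X,X)$ be the component of the identity in the space of its self-maps. The {\em Gottlieb group} $G_q(X)$ is the image of the morphism
$$\pi_q\bigl(\map_1(X,X)\bigr)\longrightarrow\pi_q(X)$$
given by evaluation at the base point \cite{Go}. Its elements are the classes which lie in the image of the connecting morphism of some fibration with fibre $X$.

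\medskip

Rationally these groups are small. F\'elix and Halperin \cite[Theorem III]{FH} proved that $G_*(X)\otimes\Q$ is concentrated in odd degrees and that its total dimension is at most the Lusternik--Schnirelmann category of $X$; see \cite{FL} for the consequences on the evaluation map. This does not locate the degrees which may occur. The expected answer is the {\em $2N$-conjecture} (see \cite[\S39]{FHT} and \cite[Conjecture 1.2]{LS}):
$$\text{\em if $X$ has dimension $N$, then $G_q(X)\otimes\Q=0$ for $q\ge 2N$.}$$
Even spheres show that the degree $2N-1$ does occur. The conjecture holds for rationally elliptic spaces, whose rational homotopy groups all vanish in degrees $q\ge2N$ by a theorem of Friedlander and Halperin \cite{FrH}. Lupton and Smith \cite{LS} proved it for Gottlieb elements whose differential in the Sullivan minimal model is a monomial.

\medskip

We settle the conjecture in the negative:

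\begin{theorem}\label{main}
For every odd integer $c>6\cdot10^6$ there is a closed simply connected smooth manifold $X$ of dimension $8c+5\,500\,003$ such that
$$G_{18c-3}(X)\otimes\Q\ne0.$$
In particular, $G_q(X)\otimes\Q\neq0$ for some $q>2\dim X$.
\end{theorem}

Thus the conjecture cannot be repaired by an additive constant:

\begin{corollary}\label{cor}
Let $\lambda<9/4$ and $\mu$ be real numbers. There are a closed simply connected manifold $X$, an integer $q>\lambda\dim X+\mu$ and a fibration $X\to Y\to S^{q+1}$ whose rationalization has no section.
\end{corollary}

The theorem is the geometric form of an algebraic statement. Set $q=18c-3$ and $D=H^*(S^{q+1};\Q)$. A central element $z$ of degree $q-1$ in a graded Lie algebra $L$ defines a deformation $\B(L,z)$ over $D$ of the cochain algebra of $L$ (see \S2). It models a fibration over $S^{q+1}$ whose connecting morphism hits $z$, but whose fibre is very large. We map it to a commutative differential graded algebra, CDGA from now on, which models a fibration with a fibre of small dimension:

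\begin{theorem}\label{algebraic}
For $c$ as above there are a finite dimensional positively graded Lie algebra $L$, a non zero central element $z\in L_{q-1}$, and a CDGA morphism $\B(L,z)\to A$ with the following properties: $A$ is finite dimensional, $A^0=\Q$, $A^1=0$, and $H(A)$ is a free $D$-module on generators of degrees at most $8c+5\,500\,000$.
\end{theorem}

The proof has three steps. In \S3 we solve the same problem for modules instead of algebras, over a Lie algebra $\g$ of dimension five. This comes down to an identity between $9\times9$ matrices, and it is the origin of the ratio $18/8$. In \S4 we embed $\g$ in a Lie algebra $L$ of triangular matrices whose cochain algebra has $\g$-invariant truncations with cohomology in degrees bounded independently of $c$. In \S5 we use these truncations to turn the module into an algebra, losing only a constant in the degrees.

\section{Gottlieb groups and thin modules}

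Our reference for Sullivan models and for cochains on graded Lie algebras is \cite{FHT}. Lie algebras have lower degrees, CDGA's and their modules have upper degrees, and lower degree $i$ means upper degree $-i$. We write $V^\sharp$ for the graded dual of $V$ and follow the Koszul sign convention. Modules over a CDGA are differential graded.

For the rest of the paper we fix an odd integer $c>6\cdot10^6$ and put
$$q=18c-3,\qquad D=\Q[e]/(e^2),\qquad |e|=q+1.$$

Let $L$ be a finite dimensional positively graded Lie algebra, with cochain algebra $\CE(L)=(\Lambda(sL)^\sharp,d)$, and let $z\in L_{q-1}$ be central. Contraction with $sz$ is a derivation $\iota$ of degree $-q$, and $d\iota+\iota d=0$. Hence
$$\B(L,z)=\bigl(D\otimes\CE(L),\,d+e\iota\bigr)$$
is a CDGA. It is a relative Sullivan algebra over $D$, and it is contravariant for Lie morphisms preserving the chosen central elements.

\begin{definition}
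Let $0\le k<q$. A $D$-module $M$ is {\em $k$-thin} if $H(M)$ is a free $D$-module on finitely many generators with degrees in $[0,k]$.
\end{definition}

\begin{lemma}\label{extension}
If $0\to M'\to M\to M''\to0$ is an exact sequence of $D$-modules in which $M'$ and $M''$ are $k$-thin, then $M$ is $k$-thin.
\end{lemma}

\begin{proof}
A module is $k$-thin if and only if its cohomology is finite dimensional, vanishes outside $[0,k]\cup[q+1,q+1+k]$, and $e\colon H^j\to H^{j+q+1}$ is bijective for $0\le j\le k$. As $k<q$, this map is then also bijective for $j=-1$ and $j=k+1$, both sides being zero. Apply the long exact sequence and the five lemma.
\end{proof}

We shall use three classical results.

(a) If $(\Lambda W,d)$ is the minimal model of a finite complex $X$, then $G_q(X_\Q)\ne0$ if and only if some derivation of $\Lambda W$ of degree $-q$, commuting with $d$ in the graded sense, is non zero on $W^q$ \cite{FH}, \cite[Proposition 29.8]{FHT}.

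(b) For a finite complex, $G_q(X_\Q)\cong G_q(X)\otimes\Q$ \cite{La}.

(c) A simply connected minimal Sullivan algebra whose cohomology is a Poincar\'e duality algebra of odd formal dimension $m\ge5$ is the model of a closed simply connected smooth $m$-manifold \cite{Ba}, \cite[Theorem 13.2]{Su}.

\begin{proposition}\label{criterion}
Suppose that $z\ne0$ and that $\B(L,z)\to A$ is a morphism to a finite dimensional CDGA, with $A^0=\Q$ and $A^1=0$, which is $k$-thin as a $D$-module. Then, for every odd $m\ge 5$ with $k+2\le m<q$, there is a closed simply connected smooth $m$-manifold $X$ with $G_q(X)\otimes\Q\ne0$.
\end{proposition}

\begin{proof}
Dividing by an acyclic ideal we may assume that $A$ vanishes above degree $k+q+1$. Let $A^\vee$ be the $A$-module $A^\sharp$, shifted so that the dual of the unit has degree $m+q+1$. It lies in degrees at least $m-k\ge2$. Let $A'=A\oplus A^\vee$ be the CDGA in which $A^\vee$ is an ideal of square zero. Then $H(A')$ is $D$-free. Moreover, if $\overline H=H(A)/eH(A)$, then up to a shift
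$$H(A^\vee)/eH(A^\vee)\cong\bigl(eH(A)\bigr)^\sharp\cong\overline H^\sharp .$$
Therefore $H(A')/eH(A')$ is the square zero extension of $\overline H$ by its dual, with top class in degree $m$. This is a Poincar\'e duality algebra.

Let $(D\otimes\Lambda W,\,d+e\theta)\stackrel{\simeq}{\to}A'$ be a minimal relative Sullivan model of $D\to A'$. Here $W=W^{\ge2}$, $(\Lambda W,d)$ is minimal, and $\theta$ is a derivation of $\Lambda W$ of degree $-q$ with $d\theta+\theta d=0$. Since $H(A')$ is $D$-free,
$$H(\Lambda W,d)=\operatorname{Tor}^D(\Q,A')=H(A')/eH(A').$$
By (c), $(\Lambda W,d)$ is the model of a closed simply connected $m$-manifold $X$.

Lift $\B(L,z)\to A'$, up to homotopy, to a morphism of $D$-algebras $f\colon\B(L,z)\to D\otimes\Lambda W$. As $|e|=q+1$, it sends the generators of degree at most $q$ into $\Lambda W$. Choose $v\in(sL)^\sharp$ of degree $q$ with $\iota v=1$. Its differential in $\B(L,z)$ is $e$ plus a quadratic expression in generators of degree less than $q$. Comparing coefficients of $e$ in the differential of $f(v)$ gives $\theta f(v)=1$. Now $\theta$ vanishes on decomposable elements of degree $q$, so it is non zero on $W^q$. We conclude by (a) and (b).
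\end{proof}

\section{A thin module over a Lie algebra of dimension five}

Let $\g$ be the graded Lie algebra with basis
$$
\begin{array}{c|ccccc}
&\xi&u&\eta&\zeta&z\\ \hline
\text{degree}&2c-1&7c-1&9c-2&16c-3&18c-4\\
\text{weight}&2&7&9&16&18
\end{array}
$$
whose non zero brackets, up to symmetry, are
$$[u,\xi]=\eta,\qquad[u,\eta]=\zeta,\qquad[\eta,\eta]=2z,\qquad[\xi,\zeta]=-2z.$$
The elements $\xi,\eta,\zeta$ are odd, and $u,z$ are even. The Jacobi identity holds because $\xi,\eta,\zeta,z$ span a Lie algebra whose brackets are central, of which $[u,-]$ is a derivation. The element $z$ is central of degree $q-1$.

The enveloping algebra $U=U\g$ is generated by $\xi$ and $u$, and it is bigraded by the numbers of occurrences of these two letters. A word of weight $w$ and length $l$ has degree $cw-l$. In $U$ we have
\begin{equation}\label{relations}
\begin{gathered}
\xi^2=0,\qquad z=\eta^2=u\xi u\xi+\xi u\xi u-\xi u^2\xi,\\
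u^3\xi-3u^2\xi u+3u\xi u^2-\xi u^3=[u,\zeta]=0.
\end{gathered}
\end{equation}

Let $P$ be the free right $U$-module with basis $p_0,\dots,p_8$, where $p_j$ has upper degree $jc$. We write an endomorphism as a matrix, $f(p_k)=\sum_ip_if_{i,k}$, so that composition is the usual matrix product. Define $\partial$ and $h$ by the following non zero entries:
$$
\begin{aligned}
\partial_{j+2,j}&=\xi\quad(0\le j\le6),&\qquad \partial_{7,0}=\partial_{8,1}&=u,\\
h_{j,j+2}&=u\xi u-\xi u^2\quad(0\le j\le4),& h_{0,7}=h_{1,8}&=\xi u\xi,\\
h_{j,j+2}&=u\xi u-\xi u^2-u^2\xi\quad(j=5,6),& h_{j+3,j}&=\lambda_ju^3\quad(0\le j\le5),
\end{aligned}
$$
where $(\lambda_0,\dots,\lambda_5)=\frac13(2,2,1,1,-1,-1)$. Then $\partial$ has upper degree $1$ and $h$ has upper degree $-q$.

\begin{lemma}\label{matrices}
$\partial^2=0$ and $\partial h+h\partial=z\cdot\mathrm{id}_P$.
\end{lemma}

\begin{proof}
Call $i-k$ the offset of the entry $(i,k)$. The offsets of $\partial$ are $2$ and $7$, those of $h$ are $-2$, $-7$ and $3$, and no entry has offset greater than $8$. Thus the only possible entries of $\partial^2$ are $\xi^2=0$, and for $\partial h+h\partial$ we have to consider the offsets $-5$, $0$ and $5$.

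Every term of offset $-5$ is a product of $\xi$ and $\xi u\xi$ in some order, so it vanishes. The entry $(i,i)$ is
$$
\begin{array}{ll}
(u\xi u-\xi u^2)\xi+(\xi u\xi)u&\text{for }i=0,1,\\[2pt]
(u\xi u-\xi u^2)\xi+\xi(u\xi u-\xi u^2)&\text{for }2\le i\le6,\\[2pt]
u(\xi u\xi)+\xi(u\xi u-\xi u^2-u^2\xi)&\text{for }i=7,8,
\end{array}
$$
where for $i=5,6$ we have dropped the term $u^2\xi^2$. All three are equal to $z$ by (\ref{relations}). Finally, the entry $(k+5,k)$ is
$$
\begin{array}{ll}
\frac23\xi u^3+\frac13u^3\xi+(u\xi u-\xi u^2-u^2\xi)u&\text{for }k=0,1,\\[3pt]
\frac13\xi u^3-\frac13u^3\xi+u(u\xi u-\xi u^2)&\text{for }k=2,3.
\end{array}
$$
These are $\frac13[u,\zeta]$ and $-\frac13[u,\zeta]$ respectively, hence zero.
\end{proof}

We give $e$ weight $18$, we give $p_j$ weight $j$, and we give weight $w$ to the dual of an element of weight $w$. In a space graded by upper degree and by weight, the {\em height} of a homogeneous element $x$ is
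$$|x|-(c-9)\wt(x).$$
In other words, it is the degree that $x$ would have if $c$ were $9$. In $\B(\g,z)$ the element $e$ has height $160$, and the generators of $\CE(\g)$ have height at least $18$.

\begin{proposition}\label{module}
There is a finite dimensional $\B(\g,z)$-module $J$, with a compatible weight grading preserved by its differential $\delta$, such that:
\begin{enumerate}
\item[(i)] $J$ is $8c$-thin.
\item[(ii)] $J=\Q\cdot1\oplus J^{\ge2}$, where $1$ has degree and weight zero, and all heights in $J$ lie in $[0,234]$.
\item[(iii)] $J=D\cdot1\oplus J^+$ as weight graded $D$-modules, with $D\cdot 1\cong D$.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $U^\sharp$ has two commuting left actions of $\g$, dual to the two regular representations. On the central element $z$ they agree up to sign. Use one of them to form the cochain complex $K=\CE(\g;U^\sharp)$. This is the dual of the standard free resolution of $\Q$ over $U$ \cite[Proposition 22.3]{FHT}, so $H(K)=\Q$ in degree and weight zero. The other action makes $K$ a left $U$-module. This structure commutes, in the graded sense, with $d$, with the contraction $\iota$, and with multiplication by $\CE(\g)$. By Cartan's formula, $d\iota+\iota d=\varepsilon z$ on $K$ for a sign $\varepsilon$.

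Put $J_0=P\otimes_UK=\bigoplus_jp_j\otimes K$. On it, $\partial$ and $h$ are $\CE(\g)$-linear and anticommute with $d$ and $\iota$. Consider the operator
$$\delta=d+\partial+e(\iota-\varepsilon h)\qquad\text{on }D\otimes J_0 .$$
By Lemma \ref{matrices}, $\delta^2=e(\varepsilon z-\varepsilon z)=0$. Hence $(D\otimes J_0,\delta)$ is a $\B(\g,z)$-module. Its differential preserves the weight, and each weight space is finite dimensional.

Filter $(J_0,d+\partial)$ by the index $j$. The first page of the spectral sequence has basis $p_0\otimes1,\dots,p_8\otimes1$. These have different weights, so there are no further differentials. Thus $H(J_0)$ has one basis element of weight $j$ and degree $jc$ for each $0\le j\le8$. The connecting morphism of
$$0\longrightarrow eJ_0\longrightarrow D\otimes J_0\longrightarrow J_0\longrightarrow0$$
vanishes, since $H(eJ_0)$ lies in weights $18,\dots,26$. It follows that $D\otimes J_0$ is $8c$-thin and that its submodule of weights at least $27$ is acyclic. Let $J$ be the quotient by this submodule. It satisfies (i).

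The weight zero part of $J$ is spanned by the cycle $1=p_0\otimes1$. An element of weight $w$ has degree $cw-l$ with $0\le l\le w/2$, and height $9w-l$. As $w\le26$, this gives (ii).

Finally, $e\cdot1$ is not a boundary. Choose a linear form $\rho$ on $J$, supported in degree $q+1$ and weight $18$, which vanishes on boundaries and has $\rho(e\cdot1)=1$. Then $x\mapsto\rho(ex)+\rho(x)e$ is a weight preserving morphism of $D$-modules $J\to D$ sending $1$ to $1$. Its kernel is the required $J^+$.
\end{proof}

\section{Invariant truncations of a cochain algebra}

Let $E_0$ be the quotient of $U$ by the span of the words which contain $\xi$ at least three times or $u$ at least three times. It is a finite dimensional $\g$-module. It is faithful, because each basis element of $\g$ involves each letter at most twice. It is non zero in at most nine degrees, the smallest being $0$ and the largest $q-1$. Let $E'$ be the trivial $\g$-module with one basis vector in each degree of $[0,q-1]$ in which $E_0$ vanishes, and set
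$$E=E_0\oplus E',\qquad L=\operatorname{End}(E)_{>0}.$$
Thus $L$ is the Lie algebra of degree raising endomorphisms of $E$. It contains $\g$. As $L$ lies in degrees $1,\dots,q-1$, the element $z$ is central in $L$.

Choose a basis of $E_0$ homogeneous for degree and weight. Its elements will be called {\em special vertices}, and the basis vectors of $E'$ {\em ordinary vertices}. The matrix units $E_{ji}\colon i\mapsto j$, for vertices with $|i|<|j|$, form a basis of $L$. Put
$$\varphi(E_{ji})=\alpha(i)+\beta(j),$$
where $\alpha(i)=\beta(i)=0$ if $i$ is ordinary, while $\alpha(i)=\wt(i)$ and $\beta(i)=18-\wt(i)$ if $i$ is special. Then $0\le\varphi\le36$, and the following two facts are immediate.

(1) In a product $E_{lj}E_{ji}=E_{li}$ the function $\varphi$ is additive if $j$ is ordinary, and it drops by $18$ if $j$ is special.

(2) An element $\gamma\in\g$ of weight $w$ is a combination of matrix units with $\varphi=18-w$, and $[\gamma,-]$ lowers $\varphi$ by $w$. Note that $w\ge2$.

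\medskip

By (1), $\varphi$ defines a filtration of the Lie algebra $L$. The associated graded Lie algebra $\overline L$ has the same basis. Its bracket is the commutator of the associative product obtained by replacing $E_{lj}E_{ji}$ by zero whenever $j$ is special. We put
$$\nu(p)=2p^2+10p.$$
For the usual Lie algebra of strictly triangular matrices, a bound of the following kind results from Kostant's theorem \cite{Ko}. We give a direct proof for $\overline L$, in which the operators $\Delta_w$ take the place of Kostant's Laplacian.

\begin{lemma}\label{kostant}
The homology of the chain complex $(\Lambda s\overline L,\partial)$ of $\overline L$ in word length $p$ is concentrated in degrees at most $\nu(p)$.
\end{lemma}

\begin{proof}
For an integer $0\le w<q-1$, let $\kappa_w(E_{ji})$ be $1$ if $|i|\le w<|j|$ and $0$ otherwise. Each $\kappa_w$ is a grading of $\overline L$, hence of its chain complex, and the degree of $E_{ji}$ is $\sum_w\kappa_w(E_{ji})$. We fix the values of all the $\kappa_w$ and work in the corresponding direct summand. Its elements of word length $p$ have degree $p+\sum_w\kappa_w$, and if there are any, then $\kappa_w\le p$ for all $w$. We identify an ordinary vertex with its degree. As at most nine degrees are not ordinary, it suffices to show that the homology in word length $p$ vanishes whenever there is a set $S$ of $2p+1$ ordinary vertices $w$ with $\kappa_w>0$.

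For an ordinary vertex $w$, let $t_w$ be the derivation of $\Lambda s\overline L$ of degree $1$ given by
$$t_w(sE_{ji})=\pm\,sE_{jw}\wedge sE_{wi}\quad\text{if }|i|<w<|j|,$$
and by zero on the other generators. The sign is chosen so that $\partial t_w(sE_{ji})=sE_{ji}$. The operator $\Delta_w=\partial t_w+t_w\partial$ commutes with $\partial$, preserves the word length and all the gradings $\kappa$, and is zero in homology. Say that a monomial {\em avoids} $w$ if $w$ is not an index of any of its factors. We claim that
\begin{equation}\label{euler}
\Delta_w(x)=\kappa_w(x)\,x\qquad\text{for every monomial $x$ avoiding $w$.}
\end{equation}

Indeed, $\partial$ is a differential operator of order at most two and $t_w$ is a derivation, so $\Delta_w$ has order at most two. Since $x\mapsto\kappa_w(x)x$ is a derivation, it is enough to check (\ref{euler}) in word length at most two. In word length at most one it holds by definition, as $w$ is the only vertex of its degree. Let $x$ have word length two. In $\partial t_w(x)$, the terms which bracket the two factors created by $t_w$ add up to $\kappa_w(x)x$. All the other terms, and also $t_w\partial(x)$, lie in the span $Y$ of the products $sE_{jw}\wedge sE_{wi}$. Thus $y=\Delta_w(x)-\kappa_w(x)x$ belongs to $Y$. By the case of word length one,
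$$\partial y=\Delta_w(\partial x)-\kappa_w(x)\,\partial x=0.$$
But $\partial$ is injective on $Y$, since it sends the above products to the linearly independent elements $\pm sE_{ji}$. So $y=0$, which proves the claim.

A monomial of word length $p$ has at most $2p$ indices, so it avoids some $w\in S$. The operators $\Delta_{w'}$ with $w'\ne w$ preserve the span of the monomials avoiding $w$. By (\ref{euler}), the product $\prod_{w\in S}(\kappa_w-\Delta_w)$, taken in any fixed order, is therefore zero in word length $p$ on our summand. In homology it is multiplication by $\prod_{w\in S}\kappa_w\ne0$.
\end{proof}

Write $C=\CE(L)$. We grade it by {\em height}, $C=\bigoplus_{n\ge0}C_n$, giving the generator dual to $sE_{ji}$ the height $1+\varphi(E_{ji})$. Each $C_n$ is finite dimensional. By (1), $d=d_0+d_1$, where $d_0$ and $d_1$ raise the height by $1$ and $19$ respectively, and $(C,d_0)=\CE(\overline L)$. By (2), the coadjoint action of $\g$ raises the height by at least $2$.

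Choose a graded complement $\Gamma_n$ of $C_n\cap\ker d_0$ in $C_n$, and set
$$I_n=\Gamma_n\oplus C_{>n}\quad(n\ge0),\qquad I_{-1}=C.$$

\begin{proposition}\label{truncation}
The $I_n$ are a decreasing sequence of $\g$-invariant differential ideals of finite codimension in $C$. The action of $\g$ on $I_{n-1}/I_n$ is trivial, and the cohomology of this complex lies in degrees $[0,\nu(n)]$.
\end{proposition}

\begin{proof}
We have $C_{>n}\subset I_n\subset C_{\ge n}$. The differential, the action of $\g$ and multiplication by a generator all raise the height, which gives the first assertion. Moreover $\g\cdot I_{n-1}\subset C_{>n}\subset I_n$. Finally, $I_{n-1}/I_n$ is the complex $d_0\colon\Gamma_{n-1}\to C_n\cap\ker d_0$, with $\Gamma_{-1}=0$. Its cohomology is the part of height $n$ of $H(C,d_0)$. This has word length at most $n$, and Lemma \ref{kostant} applies by duality.
\end{proof}

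\section{From thin modules to thin algebras}

From now on $B=\B(L,z)=D\otimes C$ and $r=235$. Recall that $e$ has height $160$, and let $F^mB$ be the span of the elements of height at least $m$. The generators of $C$ have height at most $37$, so $e\iota$ raises the height and each $F^mB$ is a differential ideal.

We first construct a module which contains $B$ as a direct summand and is approximated by thin quotients. The two descriptions of it in the proof are related by a change of variables of Mathai--Quillen type \cite{MQ}.

\begin{proposition}\label{approximation}
There is a $B$-module $T=\Q\cdot1\oplus T^{\ge2}$, with a decreasing filtration by submodules $F^mT$, $F^0T=T$, and with submodules $R_n$, $n\ge0$, such that:
\begin{enumerate}
\item[(i)] $T=B\oplus T^+$ as filtered $B$-modules, and $F^lB\cdot F^mT\subset F^{l+m}T$.
\item[(ii)] $F^{n+r}T\subset R_n\subset F^nT$.
\item[(iii)] $T/R_n$ is finite dimensional, and it is $(8c+\nu(n))$-thin whenever $8c+\nu(n)<q$.
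\end{enumerate}
\end{proposition}

\begin{proof}
Let $\g\ltimes L$ be the semidirect product for the adjoint action of $\g\subset L$. The element $(z,0)$ is central in it; put $\widetilde B=\B(\g\ltimes L,(z,0))$. The Lie morphisms
$$\tau\colon\g\ltimes L\to\g,\quad\tau(\gamma,x)=\gamma,\qquad\quad\sigma\colon\g\ltimes L\to L,\quad\sigma(\gamma,x)=\gamma+x,$$
both send $(z,0)$ to $z$. They induce morphisms of $D$-algebras $\tau^*\colon\B(\g,z)\to\widetilde B$ and $\sigma^*\colon B\to\widetilde B$. With $J$ as in Proposition \ref{module}, define
$$T=J\otimes_{\B(\g,z)}\widetilde B,$$
regarded as a $B$-module through $\sigma^*$.

The coordinates $(\gamma,x)$ identify $\widetilde B$ with $\B(\g,z)\otimes C$ as a graded algebra. Then $T=J\otimes C$, with differential
\begin{equation}\label{differential}
\delta\otimes1+1\otimes d+\sum_\gamma\pm\,v_\gamma\otimes\gamma .
\end{equation}
Here $\gamma$ runs through the basis of $\g$ and acts on $C$ by the coadjoint action, and $v_\gamma\in\CE(\g)$ is the dual generator. Let $F^mT$ be the span of the elements of total height at least $m$ in $J\otimes C$, and let $R_n=J\otimes I_n$. By Proposition \ref{truncation}, $\B(\g,z)\otimes I_n$ is a differential ideal of $\widetilde B$. So $R_n$ is a $\widetilde B$-submodule, hence a $B$-submodule. The heights in $J$ lie in $[0,r-1]$, which gives (ii).

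The last term of (\ref{differential}) vanishes on $J\otimes(I_{m-1}/I_m)$. The cohomology of this $D$-module is therefore $H(J)\otimes H(I_{m-1}/I_m)$, which is free on generators of degrees in $[0,8c+\nu(m)]$. As $T/R_n$ is an iterated extension of these modules for $0\le m\le n$, (iii) follows from Lemma \ref{extension}.

On the other hand, $(\tau,\sigma)\colon\g\ltimes L\to\g\times L$ is an isomorphism sending $(z,0)$ to $(z,z)$. Hence $\widetilde B\cong\B(\g,z)\otimes_DB$, and we get an isomorphism of $B$-modules
$$\Psi\colon J\otimes_DB\stackrel{\cong}{\longrightarrow}T.$$
The underlying space of its source is again $J\otimes C$, and $\Psi$ is induced by the substitution
$$v\longmapsto 1\otimes v+v|_{\g}\otimes1$$
on the generators $v$ of $C$. Its inverse is induced by $v\mapsto1\otimes v-v|_\g\otimes1$. By fact (2) of \S4, the restriction $v|_\g\in\CE(\g)$ vanishes unless $v$ has height at most $17$, whereas the generators of $\CE(\g)$ have height at least $18$. So $\Psi$ and its inverse preserve the filtrations by height. For $J\otimes_DB$ the terms of this filtration are submodules, and (i) follows from Proposition \ref{module}(iii) with $T^+=J^+\otimes_DB$.
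\end{proof}

It remains to remove the summand $T^+$. We do so with cones of idempotents, a device familiar from the study of dense triangulated subcategories \cite{Th}. What is left apart from $B$ will lie so deep in the filtration that we can declare it to have square zero.

\begin{proof}[Proof of Theorem \ref{algebraic}]
Let $\pi\colon T\to T$ be the projection onto $T^+$ with kernel $B$. It is a morphism of $B$-modules which preserves the filtration. Put
$$n=4r+1=941,\qquad k=8c+5\,500\,000<q.$$
Consider symbols $a_0,\dots,a_n$ and $b_1,\dots,b_{n-1}$, with $|a_j|=j$ and $|b_j|=j+1$, and write $b_0=b_n=0$. Let $M=\bigoplus_yy\otimes T$, where $y$ runs through these symbols. Its differential is the one coming from $T$ plus the $B$-linear map $\Theta$ given by
$$
\begin{array}{lll}
\Theta(a_j\otimes x)=b_j\otimes(x-\pi x)+a_{j+1}\otimes\pi x,&\ \Theta(b_j\otimes x)=0&\ (j\text{ even}),\\[3pt]
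\Theta(a_j\otimes x)=b_j\otimes(x-\pi x),&\ \Theta(b_j\otimes x)=b_{j+1}\otimes\pi x&\ (j\text{ odd}),
\end{array}
$$
the formulas for $b_j$ being used for $1\le j\le n-1$. Since $\pi(1-\pi)=0$ we have $\Theta^2=0$, and $M$ is a $B$-module. We filter it by $F^mM=\bigoplus_yy\otimes F^{m-|y|}T$, where $F^lT=T$ for $l\le0$.

\medskip

\noindent{\em Step 1: a thin quotient of $M$.}
Define the level $\ell(y)$ of a symbol by
$$\ell(a_{\rm even})=3,\qquad\ell(a_{\rm odd})=2,\qquad\ell(b_{\rm odd})=1,\qquad\ell(b_{\rm even})=0,$$
and set
$$n(y)=n-|y|+r\ell(y)\ge0,\qquad R=\bigoplus_yy\otimes R_{n(y)}.$$
If $\Theta$ has a non zero component from $y\otimes T$ to $y'\otimes T$, then $|y'|=|y|+1$ and $\ell(y')<\ell(y)$, so that $n(y)>n(y')+r$. By Proposition \ref{approximation}(ii), both $\pi$ and $1-\pi$ send $R_{n(y)}$ into $F^{n(y)}T\subset R_{n(y')}$. Hence $R$ is a submodule of $M$. The same proposition gives
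\begin{equation}\label{sandwich}
F^{n+4r}M\subset R\subset F^nM.
\end{equation}
Filtering by the level shows that $M/R$ is an iterated extension of the finite dimensional modules $y\otimes(T/R_{n(y)})$. As
$$|y|+\nu(n(y))\le n+\nu(n+3r)=941+\nu(1646)=5\,436\,033,$$
each of them is $k$-thin. By Lemma \ref{extension}, so is $M/R$.

\medskip

\noindent{\em Step 2: a smaller module with the same cohomology.}
Decompose each copy of $T$ as $B\oplus T^+$, and recall that $n$ is odd. On the copies of $T^+$, the map $\Theta$ matches $a_j$ with $a_{j+1}$ for $j$ even, and $b_j$ with $b_{j+1}$ for $j$ odd; no copy is left over. On the copies of $B$ it matches $a_j$ with $b_j$ for $1\le j\le n-1$, leaving $a_0$ and $a_n$. Identifying $a_0\otimes B$ with $B$, we obtain a decomposition of filtered $B$-modules
$$M=B\oplus M'.$$
Here $M'$ is the direct sum of $a_n\otimes B$ and of modules of the form
$$(y\otimes Z)\oplus(y'\otimes Z),\qquad\Theta(y\otimes x)=y'\otimes x,$$
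in which $Z$ is $B$ or $T^+$.

Let $Q\subset M'$ be the submodule obtained by keeping $a_n\otimes B$ and replacing, in each of the other summands, both copies of $Z$ by $F^{n-1-|y|}Z$. Then $M'/Q$ is a sum of cones of identity maps, so it is acyclic. Since $|y'|=|y|+1$, we have
$$F^nM'\subset Q\subset F^{n-1}M.$$
By (\ref{sandwich}), $R\subset F^nB\oplus Q$. Therefore
$$A=(B\oplus Q)/R$$
is a submodule of $M/R$ with acyclic quotient $M'/Q$. In particular, $A$ is finite dimensional and $k$-thin.

\medskip

\noindent{\em Step 3: the product.}
Make $B\oplus Q$ a CDGA by using the $B$-module structure of $Q$ and setting $Q\cdot Q=0$. We claim that the $B$-submodule $R$ is an ideal. Indeed, $2n-1=n+4r$, so (\ref{sandwich}) gives
$$Q\cdot R\subset F^nB\cdot Q\subset F^{2n-1}M\subset R.$$
Thus $A$ is a CDGA, and $B\to A$ is a CDGA morphism inducing the module structure used above.

Finally, the part of $M$ of degree at most $1$ is spanned by $a_0\otimes1$ and $a_1\otimes1$, and it meets $F^2M$ trivially. So $Q$ and $R$ vanish in these degrees, and $A^0=\Q$, $A^1=0$.
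\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{criterion} to the morphism of Theorem \ref{algebraic}, with $k=8c+5\,500\,000$ and the odd integer $m=k+3<q$. For the last assertion, note that $q-2m=2c-11\,000\,009>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $c$ large enough, the manifold $X$ of Theorem \ref{main} satisfies $q=18c-3>\lambda\dim X+\mu$. Choose an element of $\pi_q(\map_1(X,X))$ whose evaluation has infinite order in $\pi_q(X)$, and use it as the clutching class of a fibration $X\to Y\to S^{q+1}$. The connecting morphism $\pi_{q+1}(S^{q+1})\otimes\Q\to\pi_q(X)\otimes\Q$ is non zero, so the rationalized fibration has no section.
\end{proof}

\begin{remark}
We have not tried to optimize the additive constant in Theorem \ref{main}, and we do not claim that the ratio $9/4$ is best possible. Our construction does not decide whether the degrees of the rational Gottlieb elements of a finite complex are bounded by some function of its dimension alone.
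\end{remark}

\end{document}
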